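\documentclass[11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Qp}{\Q_p}
\newcommand{\Zp}{\Z_p}
\newcommand{\Qpbar}{\overline{\Q}_p}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Lie}{\operatorname{Lie}}

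\numberwithin{equation}{section}

\title[The rank of $p$-adic height pairings]{$p$-adic N\'eron Functions, Hankel Determinants and the Rank of $p$-adic Height Pairings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 11G50. Secondary: 11J81, 11J61, 11G10, 14G40.}

\begin{document}

\begin{abstract}
Let $A$ be an abelian variety of Mordell--Weil rank $r$ over a number field and let $p$ be a prime. We show that the cyclotomic $p$-adic height pairing on $A$ has rank at least $r/2$ for all isotropic splittings of the Hodge filtration outside a proper Zariski closed set. There is no condition on the dimension, the number field or the reduction type. For an elliptic curve without complex multiplication which is semistable above a totally split prime, the bound holds for one of the finitely many splittings that are stable under Frobenius. Over $\Q$ it holds for both of them at every supersingular prime. The proof uses $p$-adic N\'eron functions to interpolate integer values of theta functions, and compares the size and the divisibility of a Hankel determinant formed from these values.
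\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{S:intro}

The N\'eron--Tate pairing on an abelian variety $A$ over a number field $F$ is nondegenerate because it is positive definite. No such argument is available for the $p$-adic height pairings of Schneider~\cite{Sch82}, Mazur--Tate~\cite{MT83}, Coleman--Gross~\cite{CG89} and Zarhin~\cite{Zar90}. Schneider conjectured that the canonical cyclotomic pairing is nondegenerate at primes of good ordinary reduction. Statements of this kind are what makes the leading term in the $p$-adic Birch and Swinnerton-Dyer conjectures~\cite{MTT86, PR93} nonzero.

In general, the cyclotomic pairing depends on the choice, for each $v\mid p$, of a subspace $W_v\subset H^1_{\dR}(A/F_v)$ that is complementary to the holomorphic forms. Schneider's conjecture concerns the unit root subspace, while the quadratic Chabauty method~\cite{BD18} allows other choices as well. For every choice, Bianchi, Kaya and M\"uller~\cite{BKM} write the height as a sum of $p$-adic N\'eron functions, building on work of Besser, M\"uller and Srinivasan~\cite{BMS}. We use this decomposition to bound the rank of the pairing from below.

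Fix a symmetric ample line bundle $L$ on $A$. Let $\cW$ be the set of tuples $W=(W_v)_{v\mid p}$ of complementary subspaces that are isotropic for the polarisation. This is an affine space over $\Qp$, and each $W\in\cW$ defines a symmetric pairing
\[
\langle\cdot,\cdot\rangle_W\colon A(F)\times A(F)\to\Qp\,;
\]
see Section~\ref{S:heights}. For a Jacobian with its principal polarisation, this is the Coleman--Gross pairing up to a nonzero constant. Our main result is the following.

\begin{thm}\label{T:main}
Let $A$ be an abelian variety over a number field $F$, let $p$ be a prime and let $\Gamma\subset A(F)$ be a subgroup of rank $r$. For all $W$ in a nonempty Zariski open subset of $\cW$, the pairing $\langle\cdot,\cdot\rangle_W$ has rank at least $r/2$ on $\Gamma\otimes\Qp$. This open set contains tuples that come from a single subspace of $H^1_{\dR}(A/F)$.
\end{thm}

A symmetric matrix of rank $e$ has a nonzero principal minor of size $e$. So for such $W$, any $r$ independent points of $\Gamma$ include at least $r/2$ points whose $p$-adic regulator is nonzero.

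Theorem~\ref{T:main} follows from a statement that involves no choice of subspaces. Let $\fg=\bigoplus_{v\mid p}\Lie A(F_v)$ and let $\log_A\colon\Gamma\otimes\Qp\to\fg$ be the $p$-adic abelian logarithm. We put
\begin{equation}\label{E:N}
N(\Gamma)=\{x\in\Gamma\otimes\Qp\,:\,\log_A x=0\ \text{ and }\ \langle x,y\rangle_W=0\ \text{ for all }y\in\Gamma\}\,.
\end{equation}
By~\eqref{E:change} below, this space does not depend on $W$.

\begin{thm}\label{T:radical}
In the situation of Theorem~\ref{T:main}, we have $\dim_{\Qp}N(\Gamma)\le r/2$.
\end{thm}

We prove Theorem~\ref{T:radical} as follows. A section $s$ of $L$ and a point $x$ with good reduction everywhere give an integer $a_s(x)$, which records the local heights of $x$ at all finite places. For an elliptic curve over $\Q$, a power of the denominator of the $x$-coordinate is an example. In Section~\ref{S:theta} we describe this integer in two ways. The real N\'eron functions show that it is a Gaussian in $x$ times a bounded function. The $p$-adic N\'eron functions show that it is a $p$-adic analytic function of the class of $x$ modulo $N(\Gamma)$.

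In Section~\ref{S:hankel} we form a matrix with entries $a_s(x+y)$, where $x$ and $y$ run through a large box in $\Gamma$. By the parallelogram law it is diagonally dominant after scaling, so its determinant is a nonzero integer. If $N(\Gamma)$ were too large, this integer would be divisible by a power of $p$ exceeding its absolute value. We deduce Theorem~\ref{T:main} in Section~\ref{S:vary}.

\begin{rem}\label{R:short}
These results fall short of Schneider's conjecture in two respects. They give half of the expected rank, and they do not say that the unit root subspace belongs to the open set in Theorem~\ref{T:main}. In particular, we do not prove that the canonical ordinary height of a single point of infinite order is nonzero.
\end{rem}

\subsection{Elliptic curves}\label{S:ell}
For elliptic curves, the generic subspace can be replaced by one of finitely many canonical ones. Suppose that $p$ splits completely in $F$ and that $E/F$ has semistable reduction at all $v\mid p$. Frobenius then has exactly two eigenlines in $H^1_{\dR}(E/F_v)\otimes\Qpbar$ for each such $v$. We call a choice of one complementary eigenline for every $v\mid p$ a \emph{Frobenius splitting}. It defines a height pairing with values in $\Qpbar$.

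\begin{cor}\label{C:frob}
Suppose in addition that $E$ has no complex multiplication over $\overline{F}$, and let $r$ be the rank of $E(F)$. Then there are $2^{[F:\Q]}$ Frobenius splittings, and for at least one of them the height pairing has rank at least $r/2$.
\end{cor}

At a supersingular prime over $\Q$, the choice disappears.

\begin{cor}\label{C:ss}
Let $E/\Q$ be an elliptic curve of rank $r$ and let $p$ be a prime of good supersingular reduction. Then the height pairings attached to the two eigenlines of Frobenius both have rank at least $r/2$.
\end{cor}

\subsection{Previous results}
Bertrand~\cite{Ber82} proved the nonvanishing of the canonical $p$-adic height of a rational point of infinite order on an elliptic curve over $\Q$ with complex multiplication. For a general elliptic curve over $\Q$, the heights attached to two splittings differ by a multiple of the square of the logarithm, so they cannot both vanish at such a point. This is the well-known case $r=1$ of Corollary~\ref{C:ss}; see~\cite{PR93, Kob13}. Adachi, Katagiri and Shii~\cite{AKS} recently extended this nontriviality argument to other two-dimensional Galois representations. The linear algebra in Section~\ref{S:vary} is the same argument in several variables.

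Theorem~\ref{T:radical} is modelled on Waldschmidt's theorem~\cite{Wal81} that the $p$-adic rank of the units of a number field is at least half of their rank. For a simple abelian variety of dimension $g$ over $\Q$, Waldschmidt~\cite{Wal11} showed that $\log_A$ has rank at least $rg/(r+2g)$. This already bounds the rank of the generic height pairing from below, by $r/3$ when $r=g$, but the bound never exceeds $g$. See Burungale--Skinner--Wan~\cite{BSW} for recent nonvanishing results on $p$-adic abelian logarithms.

One can take the height into account by applying the algebraic subgroup theorem~\cite{Wal88} to an extension of $A$ by $\mathbb{G}_m^r$. In the absence of obstructing subgroups, this leads to $r(r+g)/(3r+2g)$, which lies between $r/3$ and $r/2$. Our argument reaches $r/2$ in all cases. It needs neither a simplicity hypothesis nor a zero estimate.

The $p$-adic estimate in \S\ref{subsec:div} is the standard one for the interpolation determinants of Laurent~\cite{Lau91}. Hankel determinants of sequences with Gaussian growth were used for irrationality questions by B\'ezivin~\cite{Bez98}.

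\subsection{Notation}
For a place $w$ of $F$, we normalise $|\cdot|_w$ so that the product formula holds without multiplicities. If $w$ is finite, then $\cO_w$ is the valuation ring of $F_w$ and $q_w$ is the size of its residue field. The letter $v$ is reserved for places above $p$, and $\Nm_v$ and $\Tr_v$ are the norm and trace from $F_v$ to $\Qp$.

We write $\log_p$ for the branch of the $p$-adic logarithm with $\log_p p=0$, and $\exp_p$ for the $p$-adic exponential, which converges on $2p\Zp$. We let $m$ be the number of roots of unity in $\Qp$. A power series over $\Zp$ is \emph{restricted} if its coefficients tend to $0$.

Replacing $L$ by a power multiplies all heights by a nonzero constant. We therefore assume that $L$ is globally generated. We fix a rigidification of $L$ at the origin and write $L^\times$ for the complement of the zero section.

\section{Heights and N\'eron functions}\label{S:heights}

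In this section we collect the facts about real and $p$-adic heights that we need. We work with functions on $L^\times$; up to sign and normalisation, N\'eron functions are obtained by composing them with a section.

\subsection{Real heights}\label{subsec:real}
For each place $w$ of $F$, there is a unique continuous locally bounded metric $\|\cdot\|_w$ on $L$ for which the isomorphism $[2]^*L\simeq L^{\otimes4}$ of rigidified line bundles is an isometry; see~\cite[\S9.5]{BG06}. If $u\in L^\times(F)$ lies above $x\in A(F)$, then
\begin{equation}\label{E:NT}
\hat h(x)=-\sum_w\log\|u\|_w
\end{equation}
is the N\'eron--Tate height of $x$ relative to $F$. It is a positive definite quadratic form on $A(F)\otimes\R$. For finite $w$, the \emph{canonical valuation} is
\[
\nu_w(u)=-\frac{\log\|u\|_w}{\log q_w}\in\Q\,.
\]

Let $\cA$ be the identity component of the N\'eron model of $A$. Then $A^0(F)=\cA(\cO_F)$ has finite index in $A(F)$.

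\begin{lem}\label{L:model}
The rigidified line bundle $L$ extends to a rigidified line bundle $\cL$ on $\cA$. For every finite place $w$ and every $x\in\cA(\cO_w)$, the function $\nu_w$ vanishes on the generators of $x^*\cL$.
\end{lem}

\begin{proof}
Since $\cA$ is regular, $L$ extends to $\cA$. After twisting by a line bundle from the base, the rigidification extends too.

View the isomorphism $[2]^*L\simeq L^{\otimes4}$ as a rational section of $\cL^{\otimes4}\otimes[2]^*\cL^{-1}$. Its divisor is vertical, so it is a sum of fibres, because the fibres of $\cA$ are integral. The divisor pulls back to zero along the zero section, and hence it is zero.

It follows that the difference $\delta$ between $\nu_w$ and the valuation defined by $\cL$ is a bounded function on $\cA(\cO_w)$ with $\delta(2x)=4\delta(x)$. Therefore $\delta=0$.
\end{proof}

\subsection{$p$-adic heights}\label{subsec:padic}
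Let $W\in\cW$ and let $v\mid p$. The \emph{canonical log function} with respect to $W_v$ is a locally analytic function
\[
\log_{L,v}\colon L^\times(F_v)\to F_v
\]
which satisfies
\begin{equation}\label{E:logfn}
\log_{L,v}(bu)=\log_pb+\log_{L,v}(u)\qquad\text{for }b\in F_v^\times\,.
\end{equation}
It is normalised so that $[2]^*L\simeq L^{\otimes4}$ is an isometry. It exists for every reduction type; see~\cite[\S4]{BMS} and~\cite[\S4]{BKM}, both based on~\cite{Bes05}. For $u\in L^\times(F)$ above $x\in A(F)$, we put
\begin{equation}\label{E:hp}
h_W(x)=\sum_{w\nmid p\infty}\nu_w(u)\log_pq_w-\sum_{v\mid p}\Tr_v\log_{L,v}(u)\,.
\end{equation}
By~\eqref{E:logfn}, this does not depend on $u$.

\begin{prop}[{\cite[\S\S4--6]{BMS}, \cite[\S5]{BKM}}]\label{P:quadratic}
The function $h_W\colon A(F)\to\Qp$ is a quadratic form. Up to sign, $h_W(x)$ is the Mazur--Tate pairing of $x$ and $\phi_L(x)$, divided by $2$, with respect to $W$ and the cyclotomic id\`ele class character.
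\end{prop}

Here $\phi_L\colon A\to A^\vee$ is the polarisation. We define
\[
\langle x,y\rangle_W=h_W(x+y)-h_W(x)-h_W(y)
\]
and extend this pairing bilinearly to $A(F)\otimes\Qp$.

\subsection{Dependence on the subspaces}\label{subsec:change}
Any complementary subspace is the graph of a linear map from $W_v$ to $H^0(A_{F_v},\Omega^1)$. The polarisation identifies $W_v$ with $\Lie A(F_v)$, and so turns this map into a bilinear form on $\Lie A(F_v)$. The graph is isotropic exactly when the form is symmetric. Thus $\cW$ is an affine space under the $\Qp$-vector space of tuples $b=(b_v)_{v\mid p}$ of symmetric $F_v$-bilinear forms on $\Lie A(F_v)$.

Under this action, the curvature form of $\log_{L,v}$ changes by a fixed nonzero multiple of $b_v$. Hence $\log_{L,v}$ changes by the corresponding quadratic form in the abelian logarithm. After rescaling the action, we obtain the usual formula
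\begin{equation}\label{E:change}
\langle x,y\rangle_{W+b}=\langle x,y\rangle_W+\sum_{v\mid p}\Tr_v\,b_v(\log_Ax,\log_Ay)\,;
\end{equation}
compare~\cite{CG89, Zar90, BMS}.

We use~\eqref{E:change} to extend scalars. A point of $\cW(\Qpbar)$ is a choice of an isotropic complementary subspace for each embedding $F\hookrightarrow\Qpbar$, and it defines a pairing on $A(F)\otimes\Qpbar$.

\section{Integer values of theta functions}\label{S:theta}

In this section and the next, we fix $W\in\cW$ and drop it from the notation.

\begin{defn}\label{D:a}
Let $s\in H^0(\cA,\cL)$ and $x\in A^0(F)$. If $s(x)=0$, we put $a_s(x)=0$. Otherwise we put
\[
a_s(x)=\prod_{w\nmid\infty}q_w^{\,m\,\nu_w(s(x))}\,.
\]
\end{defn}

By Lemma~\ref{L:model}, the exponents are nonnegative integers and almost all of them vanish. Hence $a_s(x)\in\Z$.

\subsection{The archimedean description}\label{subsec:arch}
On the compact group $A_\infty=\prod_{w\mid\infty}A(F_w)$, consider the continuous function
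\[
\theta_s(z)=\prod_{w\mid\infty}\|s(z_w)\|_w^{\,m}\,.
\]
Equation~\eqref{E:NT} with $u=s(x)$ gives
\begin{equation}\label{E:arch}
a_s(x)=e^{m\hat h(x)}\,\theta_s(x)\qquad\text{for }x\in A^0(F)\,.
\end{equation}

\begin{lem}\label{L:sections}
There are a finite set $\cS\subset H^0(\cA,\cL)$ and constants $0<c_0\le c_1$ such that
\[
c_0\le\max_{s\in\cS}\theta_s(z)\le c_1\qquad\text{for all }z\in A_\infty\,.
\]
\end{lem}

\begin{proof}
Let $z\in A_\infty$. Since $L$ is globally generated, the sections vanishing at $z_w$ form a proper $F$-subspace of $H^0(A,L)$ for each $w\mid\infty$. Choose $s$ outside the union of these finitely many subspaces. After multiplication by a positive integer, $s$ extends to $\cA$. Then $\theta_s$ is positive on a neighbourhood of $z$, and the result follows from the compactness of $A_\infty$.
\end{proof}

\subsection{The $p$-adic description}\label{subsec:interp}
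We now show that $a_s$ is interpolated by a power series in the logarithm and the height.

\begin{prop}\label{P:interp}
There are an open subgroup $U\subset\prod_{v\mid p}A(F_v)$ and a $\Zp$-lattice $\Lambda\subset\fg$ such that $\log_A$ maps $U$ isomorphically onto $\Lambda$, with the following property. For each $s\in\cS$, there is a restricted power series $\Phi_s$ over $\Zp$ in the coordinates of $\Lambda$ such that
\begin{equation}\label{E:interp}
a_s(x)=\Phi_s(\log_Ax)\,\exp_p\big(m\,h(x)\big)
\end{equation}
for all $x\in A^0(F)\cap U$ with $h(x)\in2p\Zp$.
\end{prop}

\begin{proof}
For each $v\mid p$, let $e_v$ be a generator of $\cL$ on a Zariski neighbourhood of the zero section of $\cA\otimes\cO_v$. We choose it so that it restricts to the rigidification. Write $s=f_{s,v}\,e_v$. For $z=(z_v)$ in the kernel of reduction, put
\[
f_s(z)=\prod_{v\mid p}\Nm_v f_{s,v}(z_v)\,,\qquad
\mu(z)=\sum_{v\mid p}\Tr_v\log_{L,v}\big(e_v(z_v)\big)\,.
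\]
Both functions are $\Qp$-analytic near the origin, and $f_s(0)\in\Zp$. All $\nu_w$ vanish on the rigidification, so~\eqref{E:hp} shows that $\mu(0)=-h(0)=0$.

Take $U$ inside the kernel of reduction and so small that $\log_A$ maps it isomorphically onto a lattice $\Lambda$. Replacing $U$ by $p^kU$ multiplies the Taylor coefficients of degree $j$ of a function by $p^{kj}$. Since $\cS$ is finite, we may therefore assume that the functions $f_s$ and $\mu/(2p)$ are given on $\Lambda$ by restricted power series over $\Zp$. The same then holds for
\[
\Phi_s=\big(f_s\cdot\exp_p\mu\big)^m\,.
\]

Let $x$ be as in the statement. If $s(x)=0$, both sides of~\eqref{E:interp} vanish. Otherwise, they are the $m$-th powers of
\[
\alpha=\prod_{w\nmid\infty}q_w^{\,\nu_w(s(x))}\qquad\text{and}\qquad
\beta=f_s(x)\exp_p\big(\mu(x)+h(x)\big)\,,
\]
which lie in $\Qp^\times$. Lemma~\ref{L:model} gives $\nu_v(s(x))=\ord_vf_{s,v}(x)$ for $v\mid p$, and hence $\ord_p\alpha=\ord_p\beta$. Moreover, \eqref{E:hp} with $u=s(x)$ and~\eqref{E:logfn} give
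\[
h(x)=\log_p\alpha-\log_pf_s(x)-\mu(x)\,,
\]
so that $\log_p\alpha=\log_p\beta$. Therefore $\alpha/\beta$ is a root of unity in $\Qp$, and $\alpha^m=\beta^m$.
\end{proof}

\section{A Hankel determinant}\label{S:hankel}

The goal of this section is to prove Theorem~\ref{T:radical}. We may assume that $r\ge1$. Neither $\Gamma\otimes\Qp$ nor $N(\Gamma)$ changes when $\Gamma$ is replaced by a subgroup of finite index. After replacing $\Gamma$ by a sufficiently divisible multiple, we may therefore assume the following.
\begin{enumerate}
\item\label{G1} The group $\Gamma$ is torsion-free and contained in $A^0(F)\cap U$.
\item\label{G2} We have $h(\Gamma)\subset2p\Zp$, and hence $\langle\Gamma,\Gamma\rangle\subset2p\Zp$.
\item\label{G3} We have $c_1\sum_{z\in\Gamma\setminus\{0\}}e^{-m\hat h(z)}<c_0$.
\end{enumerate}
Condition~\eqref{G3} can be met because $\hat h$ is positive definite.

For each $y\in\Gamma$, we use Lemma~\ref{L:sections} to choose $s_y\in\cS$ with
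\begin{equation}\label{E:sy}
\theta_{s_y}(2y)\ge c_0\,.
\end{equation}
For a finite subset $X\subset\Gamma$, we define
\[
\Delta(X)=\det\big(a_{s_y}(x+y)\big)_{x,y\in X}\in\Z\,.
\]

\subsection{Nonvanishing and size}\label{subsec:size}

\begin{prop}\label{P:size}
For every finite subset $X\subset\Gamma$, we have
\[
0<|\Delta(X)|\le(2c_1)^{\#X}\exp\Big(4m\sum_{x\in X}\hat h(x)\Big)\,.
\]
\end{prop}

\begin{proof}
The parallelogram law reads $\hat h(x+y)=2\hat h(x)+2\hat h(y)-\hat h(x-y)$. Together with~\eqref{E:arch}, it gives
\[
a_{s_y}(x+y)=e^{2m\hat h(x)}\,B_{x,y}\,e^{2m\hat h(y)}\,,\qquad
B_{x,y}=e^{-m\hat h(x-y)}\,\theta_{s_y}(x+y)\,.
\]
The entries of $B$ are nonnegative. By~\eqref{E:sy}, the diagonal entries lie in $[c_0,c_1]$. By condition~\eqref{G3}, the other entries in each column have sum less than $c_0$.

Hence $B$ is strictly diagonally dominant, and so $\det B\ne0$. Its absolute value is at most the product of the column sums, each of which is at most $2c_1$.
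\end{proof}

\subsection{Divisibility}\label{subsec:div}
We first recall the estimate for interpolation determinants in the form that we need.

\begin{lem}\label{L:laurent}
Let $e\ge1$, let $G_1,\dots,G_n\in\Zp[[t_1,\dots,t_e]]$ and let $z_1,\dots,z_n\in p\Zp^e$. If $T$ is a positive integer with $T^e\le n/2$, then
\[
\ord_p\det\big(G_j(z_i)\big)\ge nT/2\,.
\]
\end{lem}

\begin{proof}
Expand each $G_j$ into monomials. The determinant becomes a convergent $\Zp$-linear combination of determinants $\det(z_i^{k_j})$, where $k_1,\dots,k_n\in\Z_{\ge0}^e$. Such a term vanishes unless the $k_j$ are distinct, and its valuation is at least the sum of their total degrees.

There are at most $T^e$ multi-indices of total degree less than $T$. So in every nonzero term, at least $n/2$ of the $k_j$ have total degree at least $T$.
\end{proof}

From now on, we put $e=r-\dim N(\Gamma)$. Since $\log_A$ is injective on $\Gamma$, we have $e\ge1$.

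\begin{prop}\label{P:div}
Let $X\subset p\Gamma$ have $n$ elements and let $T$ be a positive integer with $T^e\le n/2$. Then $\ord_p\Delta(X)\ge nT/2$.
\end{prop}

\begin{proof}
The quotient of $\Gamma\otimes\Zp$ by its intersection with $N(\Gamma)$ is free of rank $e$. A choice of basis gives a surjection
\[
\pi\colon\Gamma\otimes\Zp\to\Zp^e\,.
\]
By the definition~\eqref{E:N} of $N(\Gamma)$, the map $\log_A$ and the maps $\langle\cdot,y\rangle$ for $y\in\Gamma$ factor through $\pi$. By conditions~\eqref{G1} and~\eqref{G2}, they induce $\Zp$-linear maps
\[
\ell\colon\Zp^e\to\Lambda\qquad\text{and}\qquad\ell_y\colon\Zp^e\to2p\Zp\,.
\]
For $y\in X$, we put
\[
G_y(t)=\Phi_{s_y}\big(\ell(t)+\log_Ay\big)\,\exp_p\big(m\,\ell_y(t)+m\,h(y)\big)\,.
\]
The first factor is a restricted power series composed with an affine map over $\Zp$. The second is the exponential of an affine function with coefficients in $2p\Zp$. Hence $G_y\in\Zp[[t_1,\dots,t_e]]$.

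Now apply Proposition~\ref{P:interp} to $x+y$, and use $h(x+y)=h(x)+\langle x,y\rangle+h(y)$. This gives
\[
a_{s_y}(x+y)=\exp_p\big(m\,h(x)\big)\,G_y\big(\pi(x)\big)\,.
\]
The first factor is a unit that depends only on the row $x$, and $\pi(x)\in p\Zp^e$ for $x\in X$. The result follows from Lemma~\ref{L:laurent}.
\end{proof}

\subsection{Comparison of the two estimates}

\begin{proof}[Proof of Theorem~\ref{T:radical}]
Let $\gamma_1,\dots,\gamma_r$ be a basis of $\Gamma$. For an integer $K\ge2$, we take
\[
X=\Big\{p\sum_{i=1}^rn_i\gamma_i\,:\,0\le n_i<K\Big\}\,,\qquad n=\#X=K^r\,.
\]
The points of $X$ have N\'eron--Tate height $O(K^2)$. By Proposition~\ref{P:size}, the integer $\Delta(X)$ is nonzero and
\[
\log|\Delta(X)|\le c\,nK^2
\]
for a constant $c$ that does not depend on $K$. On the other hand, Proposition~\ref{P:div} with $T=\lfloor(n/2)^{1/e}\rfloor$ gives
\[
\log|\Delta(X)|\ge\tfrac12\,nT\log p\,.
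\]
Hence $\lfloor(K^r/2)^{1/e}\rfloor\log p\le2cK^2$ for all $K$. Letting $K$ tend to infinity, we find $r/e\le2$. This means that $\dim N(\Gamma)=r-e\le r/2$.
\end{proof}

\begin{rem}
When $e=r/2$, the two estimates have the same order of magnitude, and the method gives no contradiction. The first such case is $r=2$, $e=1$. It is analogous to the four exponentials problem.
\end{rem}

\section{Varying the subspaces}\label{S:vary}

In this section we show that $N(\Gamma)$ is the radical of $\langle\cdot,\cdot\rangle_W$ for suitable $W$. We then prove the remaining statements of the introduction.

\subsection{Generic subspaces}

\begin{lem}\label{L:rankone}
Let $B$ be a symmetric bilinear form on a vector space, with radical $R$. Let $\omega$ be a linear form that does not vanish on $R$, and let $t$ be a nonzero scalar. Then the radical of $B+t\,\omega\otimes\omega$ is $R\cap\ker\omega$.
\end{lem}

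\begin{proof}
Clearly $R\cap\ker\omega$ lies in the new radical. Conversely, let $y$ be in the new radical, and choose $x\in R$ with $\omega(x)\ne0$. Pairing $y$ with $x$ gives $t\,\omega(x)\omega(y)=0$. Thus $\omega(y)=0$, and therefore $y\in R$.
\end{proof}

For each embedding $\tau\colon F\hookrightarrow\Qpbar$, choose a basis of the invariant differentials on $A\otimes_\tau\Qpbar$. Together these form a basis $\omega_1,\dots,\omega_d$ of the dual of $\fg\otimes\Qpbar$, where $d=[F:\Q]\dim A$. We view each $\omega_i$ as a linear form on $\Gamma\otimes\Qpbar$ by composing it with $\log_A$.

Fix $W\in\cW(\Qpbar)$. By~\eqref{E:change}, for each $t\in\Qpbar^{\,d}$ there is a point $W(t)\in\cW(\Qpbar)$ such that
\[
\langle\cdot,\cdot\rangle_{W(t)}=\langle\cdot,\cdot\rangle_W+\sum_{i=1}^dt_i\,\omega_i\otimes\omega_i\,.
\]

\begin{prop}\label{P:grid}
Let $S_1,\dots,S_d\subset\Qpbar$ be sets with two elements each. Then there is some $t\in S_1\times\dots\times S_d$ such that the radical of $\langle\cdot,\cdot\rangle_{W(t)}$ on $\Gamma\otimes\Qpbar$ is $N(\Gamma)\otimes\Qpbar$. For this $t$, the pairing has rank at least $r/2$.
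\end{prop}

\begin{proof}
Choose $t$ in the product so that the radical $R$ has minimal dimension. Suppose that some $\omega_i$ does not vanish on $R$. By Lemma~\ref{L:rankone}, replacing $t_i$ by the other element of $S_i$ makes the radical smaller, which is a contradiction.

Hence $\log_A$ vanishes on $R$. By~\eqref{E:N} and~\eqref{E:change}, this means that $R=N(\Gamma)\otimes\Qpbar$. The last assertion follows from Theorem~\ref{T:radical}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Fix a basis of $\Gamma\otimes\Qp$. By~\eqref{E:change}, the minors of the Gram matrix of $\langle\cdot,\cdot\rangle_W$ are polynomial functions on $\cW$ with coefficients in $\Qp$. By Proposition~\ref{P:grid}, some minor of size at least $r/2$ is a nonzero polynomial. It is therefore nonzero on a nonempty Zariski open subset of $\cW$.

This subset is also open in the $p$-adic topology. The isotropic complementary subspaces of $H^1_{\dR}(A/F)$ form an affine space over $F$, whose image in $\cW$ is dense by weak approximation. This proves the second assertion.
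\end{proof}

\subsection{Frobenius splittings}
We now specialise to the setting of \S\ref{S:ell}, so that $F_v=\Qp$ for all $v\mid p$. In this case, $\cW(\Qpbar)$ is a product of affine lines, one for each $v\mid p$, and the $t_i$ above are coordinates on these lines. At a place of multiplicative reduction, we use the Frobenius attached to the branch $\log_p$.

\begin{lem}\label{L:noncritical}
Let $v\mid p$. Then Frobenius has two distinct eigenlines in $H^1_{\dR}(E/F_v)\otimes\Qpbar$. Both are complementary to the holomorphic forms, unless $E$ has complex multiplication and good ordinary reduction at $v$.
\end{lem}

\begin{proof}
Suppose that the reduction is good supersingular. The eigenvalues have valuation $1/2$, so they are distinct and conjugate over $\Qp$. The eigenlines are then not defined over $\Qp$, whereas the line of holomorphic forms is.

In the remaining cases, the eigenvalues have valuations $0$ and $1$, and the unit root line is complementary; see~\cite{IW03}. If the reduction is good ordinary, then the other eigenline is the holomorphic line exactly when the local $p$-adic Galois representation splits. This forces $E$ to have complex multiplication by~\cite[Chapter~IV, A.2.4]{Ser68}.

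If the reduction is multiplicative, then the other eigenline is the holomorphic line exactly when the Tate parameter $q_E$ satisfies $\log_pq_E=0$. In that case $q_E$ would be a power of $p$ times a root of unity. This is impossible, because $q_E$ is transcendental by the theorem of Barr\'e-Sirieix, Diaz, Gramain and Philibert~\cite{BDGP96}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:frob}]
By Lemma~\ref{L:noncritical}, the Frobenius splittings form a product of $[F:\Q]$ two-element sets in $\cW(\Qpbar)$. Now apply Proposition~\ref{P:grid} with $\Gamma=E(F)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:ss}]
By Lemma~\ref{L:noncritical} and Proposition~\ref{P:grid}, one of the two pairings has rank at least $r/2$. The two eigenlines are conjugate over $\Qp$. By~\eqref{E:change}, so are the two Gram matrices with respect to a basis of $E(\Q)\otimes\Q$. Hence they have the same rank.
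\end{proof}

\end{document}
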